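\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{df}[thm]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\begin{document}

\title{Seiberg-Witten Signs, Prism Manifolds, and Circle Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct pairs of closed oriented 4-manifolds which are
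homeomorphic but not diffeomorphic, although both members have fixed
point free circle actions and both have positive scalar curvature.
They are distinguished by comparing the signs of two twisted
Seiberg-Witten degrees. The same comparison shows that a
diffeomorphism of a closed oriented 3-manifold which is smoothly
pseudo-isotopic to the identity is isotopic to the identity. In
particular the Friedman-Witt twist, which is topologically
pseudo-isotopic to the identity, is not smoothly so.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks whether a 4-manifold with a circle action is
determined, among such manifolds, by its homeomorphism type. The
evidence has pointed toward a positive answer. Simply connected
examples are connected sums of standard pieces, by Fintushel's
classification \cite{F} and the Poincar\'e conjecture. For actions
without fixed points, Baldridge \cite{Bal} showed that the
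Seiberg-Witten invariants are sums of invariants of the quotient
3-orbifold. Chen \cite{Ch} proved that a group with infinite center is
the fundamental group of only finitely many smooth 4-manifolds with
fixed point free circle actions, and he asked whether their smooth
classification is topological in nature.

We show that it is not. A {\em metacyclic prism manifold} is a
spherical 3-manifold whose fundamental group is not cyclic but has
cyclic Sylow 2-subgroups. The smallest is the quotient of $S^3$ by the
binary dihedral group of order 12.

\begin{thmA}
For each metacyclic prism manifold $P$ there are two
orientation-preserving involutions of $P\#P$ whose mapping tori $X_0$
and $X_1$ are homeomorphic but not diffeomorphic. Moreover:
\begin{enumerate}
\item $X_0$ has a fixed point free circle action, and $X_1$ has a free
circle action.
\item $X_0$ and $X_1$ both have metrics of positive scalar curvature.
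\item $X_0\#\CP^2\cong X_1\#\CP^2$ and
$X_0\#\overline{\CP}^2\cong X_1\#\overline{\CP}^2$.
\end{enumerate}
\end{thmA}

Positive scalar curvature rules out irreducible solutions, and the
usual gauge theoretic invariants survive a blow-up. So (2) and (3)
place this pair beyond the reach of those invariants. We know of no
earlier exotic pair of closed orientable 4-manifolds with any one of
the three properties (circle actions on both, positive scalar
curvature on both, or diffeomorphic blow-ups).

The two involutions differ by the twist $\tau$ along the separating
sphere of $P\#P$. On a sum of two metacyclic prism manifolds this
twist is homotopic to the identity by a theorem of Hendriks \cite{He},
and it is not isotopic to the identity by a theorem of Friedman and
Witt \cite{FW}. Recall that a diffeomorphism $\varphi$ of $Y$ is {\em
smoothly pseudo-isotopic} to the identity if some diffeomorphism of
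$Y\times[0,1]$ restricts to the identity on $Y\times 0$ and to
$\varphi$ on $Y\times1$. Kwasik and Schultz \cite{KS} proved that
$\tau$ has this property with homeomorphisms in place of
diffeomorphisms. Thus topological pseudo-isotopy does not imply
isotopy in dimension three. Their work left the smooth question open,
and our second theorem answers it for every closed oriented
3-manifold.

\begin{thmB}
A diffeomorphism of a closed connected oriented 3-manifold which is
smoothly pseudo-isotopic to the identity is isotopic to the identity.
\end{thmB}

In particular the Friedman-Witt twist is topologically, but not
smoothly, pseudo-isotopic to the identity.

Both theorems come from one invariant. Let $G=\pi_1(P)$. We call a
homomorphism $c:\pi_1(M)\to G$ {\em admissible} if $H^*(M;\ell)=0$,
where $\ell$ is the flat real line bundle given by $c$ and the
nontrivial character $G\to\{\pm1\}$. A spin structure on $Y$ induces
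two spin structures on $S^1\times Y$. We write $\s_+$ for the one with
periodic spinors and $\s_-$ for the one which extends over
$D^2\times Y$.

\begin{thmC}
Let $P$ be a metacyclic prism manifold. For closed spin 4-manifolds
$(M,\s)$ and conjugacy classes of admissible homomorphisms
$c:\pi_1(M)\to G$ there is a diffeomorphism invariant
$\eps(M,\s,c)\in\{\pm1\}$ with the following properties.
\begin{enumerate}
\item If $c$ is the projection, then $\eps(S^1\times P,\s_+,c)=-1$ and
$\eps(S^1\times P,\s_-,c)=1$.
\item If $c$ is onto, then $\eps$ is unchanged by connected sum with a
homotopy 4-sphere.
\end{enumerate}
\end{thmC}

The invariant is built from the Seiberg-Witten equations twisted by a
flat $\Pin(2)$-bundle. These are special cases of Nakamura's
$\Pin^-(2)$-monopole equations \cite{N}. Their degree was introduced
by Miyazawa \cite{Mi} to detect exotic surfaces, and it was defined
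for homology $S^1\times S^3$'s by Miyazawa, Park and Taniguchi
\cite{MPT}. Those papers use the absolute value of the degree, which
is $1$ in positive scalar curvature. Our point is that the signs carry
information. If two representations of $G$ agree on a Sylow
2-subgroup, then the signs of their degrees can be compared
canonically. On a manifold with a circle action we reduce the
comparison to the quotient, much as in \cite{Bal}, and there it
becomes the parity of a difference of eta invariants.

\section{Twisted Seiberg-Witten equations}

Manifolds are smooth and oriented. Until section \ref{sec:results}
they need not be connected.

\subsection{Definitions}

Let $M$ be a closed spin Riemannian 4-manifold. Its spinor bundles
$S^\pm$ are right $\BH$-modules, and we give them the complex
structure $i$. For an imaginary 1-form $a$ and a section $\Phi$ of
$S^+$ put
\[
f(a,\Phi)=\bigl(d^*a,\ d^+a-q(\Phi),\ D\Phi+a\cdot\Phi\bigr),
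\]
where $q$ is the usual quadratic map. We normalize $q$ so that, by the
Weitzenb\"ock formula, every zero of $f$ satisfies
\begin{equation}\label{eq:weitz}
\tfrac12\Delta|\Phi|^2+\tfrac14\scal\,|\Phi|^2+|\Phi|^4\le0,
\qquad \Delta=d^*d.
\end{equation}

The group $\Pin(2)=U(1)\cup U(1)j\subset\Sp(1)$ acts on spinors by
right multiplication and on forms through $\pi_0\Pin(2)=\{\pm1\}$. The
map $f$ is equivariant, so we may twist it by a flat $\Pin(2)$-bundle.
Let $V$ be the associated flat quaternionic line bundle and $\ell$ the
associated flat real line bundle. The forms now take values in $\ell$,
the spinors are sections of the real bundles $S^\pm\otimes_\BH V$, and
\eqref{eq:weitz} still holds. Write
\[
f=\D+Q,\qquad \D=\delta\oplus D_V,\qquad \delta=d^*+d^+,
\]
where $Q$ is quadratic and of order zero.

Assume from now on that $H^*(M;\ell)=0$. Then $\delta$ is invertible.
The signature of $M$ equals its signature with coefficients in $\ell$,
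which is zero, so $D_V$ has index zero. At a zero of $f$ the maximum
principle gives
\begin{equation}\label{eq:bound}
|\Phi|^2\le\max(0,-\tfrac14\min\scal),\qquad a=\delta^{-1}(0,q(\Phi)).
\end{equation}
Hence the zeros of $f$ are bounded in the supremum norm, uniformly
over compact families of metrics.

\subsection{Orientations and degrees}

We use the following elementary description of orientations (cf.\
\cite{BF}). Let $L$ be a real elliptic operator of index zero. A {\em
corrector} of $L$ is a smoothing operator $K$ of finite rank for which
$L+K$ is invertible. Two correctors are equivalent if
\[
\det\bigl((L+K)^{-1}(L+K')\bigr)>0 .
\]
The two equivalence classes are the {\em orientations} of $L$. An
invertible operator has a {\em canonical} orientation, given by $K=0$.
A corrector of $L$ also corrects all nearby operators, so orientations
form a double cover of any continuous family. They can therefore be
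transported along paths, and transport around the boundary of a square
of operators is trivial. Orientations $o,o'$ determine an orientation
$o\oplus o'$ of the direct sum. If $k$ is odd, then $o^{\oplus k}$
determines $o$.

Let $K$ be a corrector of $D_V$, extended by zero on forms. Then
\[
(\D+K)^{-1}f=1+(\D+K)^{-1}(Q-K)
\]
is a compact perturbation of the identity on the Banach space of
continuous sections, and its zeros are smooth. Its Leray-Schauder
degree on a large ball depends only on the orientation $o$ defined by
$K$. We call it $\deg(f,o)$. It changes sign when $o$ is reversed.

\begin{lem}\label{lem:odd}
The integer $\deg(f,o)$ is odd.
\end{lem}

\begin{proof}
Put $b(\Phi)=\delta^{-1}(0,q(\Phi))$. The map in question is
\[
(a,\Phi)\mapsto
\bigl(a-b(\Phi),\ \Phi+(D_V+K)^{-1}(a\cdot\Phi-K\Phi)\bigr).
\]
Deform $a$ linearly to $b(\Phi)$ in the second component. This does
not change the zero set. Then shrink $b(\Phi)$ to $0$ in the first
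component; the zero set stays bounded. The result is the product of
the identity with an odd map of $\Phi$, and Borsuk's theorem applies.
\end{proof}

\begin{df}
The {\em Seiberg-Witten orientation} $o_V$ of $D_V$ is the orientation
for which $\deg(f,o_V)>0$.
\end{df}

\begin{lem}\label{lem:swor}
The orientation $o_V$ is preserved by transport along any path of
metrics. If the metric has positive scalar curvature, then $D_V$ is
invertible and $o_V$ is its canonical orientation.
\end{lem}

\begin{proof}
Over a short interval of the path one corrector can be used, and the
zeros are uniformly bounded. So the first claim is the homotopy
invariance of the degree. If $\scal>0$, then $D_V$ is invertible by
the Lichnerowicz formula. By \eqref{eq:bound} the only zero of $f$ is
the origin. There $\D^{-1}f$ has the identity as its derivative, so
the degree for the canonical orientation is $1$.
\end{proof}

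\section{Prism manifolds and the invariant}

\subsection{Two representations}

Let $m\ge3$ be odd, let $n$ be even and prime to $m$, and put
$\omega=e^{2\pi i/m}$. The matrices
\[
x=e^{\pi i/n}\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
y=\begin{pmatrix}\omega&0\\0&\omega^{-1}\end{pmatrix}
\]
generate a group
$G=\langle x,y\mid x^{2n}=y^m=1,\ xyx^{-1}=y^{-1}\rangle\subset U(2)$
which acts freely on $S^3$. By the classification of spherical space
forms \cite{Sc}, the quotients $P=S^3/G$ are exactly the metacyclic
prism manifolds. For each integer $\alpha$ define
\[
\rho_\alpha:G\to\Pin(2),\qquad x\mapsto j,\quad y\mapsto\omega^\alpha .
\]
Let $V_\alpha$ denote the associated flat quaternionic line bundles.
All the $\rho_\alpha$ agree on the subgroup $\langle x\rangle$, whose
index $m$ is odd. They all give the same line bundle $\ell$.

For a flat bundle $V$ over a spin Riemannian 3-manifold $Y$, let
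$\xi(Y,V)=\frac12(\eta+\dim\ker)$ be the reduced eta invariant of the
Dirac operator on $S\otimes_\BC V$. When $V$ is quaternionic, this
operator is the complexification of the one on $S\otimes_\BH V$.

\begin{lem}\label{lem:eta}
Give $P$ the round metric. For some $\alpha$, the number
$\xi(P,V_\alpha)-\xi(P,V_0)$ is a quotient of two odd integers. The
same $\alpha$ works for all spin structures and both orientations.
\end{lem}

\begin{proof}
A spin structure on $P$ is a character $\kappa$ of $G$ with
$\kappa^2=\det$. Up to a sign which depends on the orientation,
\[
\xi(P,V)=\frac1{|G|}\sum_{g\ne1}\frac{\chi_V(g)\,\kappa(g)}{\det(1-g)},
\]
where $\chi_V$ is the complex character of $V$ (see \cite[II]{APS} and
\cite{BG}). The characters of $V_\alpha$ and $V_0$ differ only at the
elements $g=x^{2r}y^s$ with $y^s\neq1$. Put $\zeta=e^{2\pi ir/n}$ and
$w=\omega^s$. Then $g=\mathrm{diag}(\zeta w,\zeta w^{-1})$ and
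\[
\kappa(g)=(\det x)^r=(-1)^r\zeta,\qquad
\chi_{V_\alpha}(g)-\chi_{V_0}(g)=(-1)^r(w^\alpha+w^{-\alpha}-2).
\]
Partial fractions and the identity
$\sum_{\zeta^n=1}(1-\zeta w)^{-1}=n/(1-w^n)$ give
\[
\sum_{\zeta^n=1}\frac{\zeta}{(1-\zeta w)(1-\zeta w^{-1})}=n\,u(w),
\qquad u(w)=\frac{1+w^n}{(1-w^n)(w-w^{-1})}.
\]
Since $u(w)=u(w^{-1})$ and $|G|=2mn$, we obtain
\begin{equation}\label{eq:eta}
m\bigl(\xi(P,V_\alpha)-\xi(P,V_0)\bigr)
=\sum_{s=1}^{(m-1)/2}(\omega^{\alpha s}+\omega^{-\alpha s}-2)\,u(\omega^s).
\end{equation}
The right side is Galois invariant, hence rational.

Now reduce modulo a prime of $\BZ[\omega]$ over $2$. The $m$-th roots
of unity remain distinct. Therefore each $u(\omega^s)$ is defined and
nonzero, and the elements $\omega^s+\omega^{-s}$, $1\le s\le(m-1)/2$,
are distinct and nonzero. In characteristic two,
$w^\alpha+w^{-\alpha}$ is a monic polynomial of degree $\alpha$ in
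$w+w^{-1}$ with no constant term. By Vandermonde's determinant the
matrix $(\omega^{\alpha s}+\omega^{-\alpha s})$, with
$1\le\alpha,s\le(m-1)/2$, is invertible. So \eqref{eq:eta} is nonzero
modulo the prime for some $\alpha$.
\end{proof}

For the group of order 12 we have $m=3$ and $n=2$, and $\alpha=1$
gives the value $\pm1/3$. In general, fix $\alpha$ as in Lemma
\ref{lem:eta} and write $V=V_\alpha$ and $V'=V_0$.

\subsection{Comparing the orientations}

Let $G$ act diagonally on $\BC^2\oplus\BC^2$ and put $B=S^7/G$. This
manifold contains $P$. For a connected manifold $M$ of dimension at
most four, homotopy classes of maps $M\to B$ correspond to conjugacy
classes of homomorphisms $\pi_1(M)\to G$, and we use the letter $c$
for both. We regard $V$, $V'$ and $\ell$ as flat bundles over $B$ and
keep the same names for their pullbacks.

\begin{lem}\label{lem:k}
For some odd $k$ there is an isomorphism
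$\phi:V^{\oplus k}\to V'^{\oplus k}$ of $\Sp(k)$-bundles over $B$.
\end{lem}

\begin{proof}
The class $V-V'\in KSp(B)$ vanishes on the $m$-fold cover
$S^7/\langle x\rangle$. By the projection formula for the transfer, it
is annihilated by the class in $KO(B)$ of the associated permutation
bundle. That class is $m$ plus a nilpotent element, so $V-V'$ is
annihilated by a power $k\geq m$ of $m$. As $\dim B=7$, stably
isomorphic $\Sp(k)$-bundles over $B$ are isomorphic.
\end{proof}

Let $\gamma_0\subset B$ be an embedded loop representing $x$. Near
$\gamma_0$ the flat $\Pin(2)$-bundles underlying $V$ and $V'$ are
isomorphic. Since $\Sp(k)$ is simply connected, we may assume that
near $\gamma_0$ the map $\phi$ is the sum of $k$ copies of such an
isomorphism. Fix $k$ and $\phi$ once and for all. Let $A_s$,
$0\le s\le1$, be the straight path of connections from the flat
connection of $V^{\oplus k}$ to the pullback under $\phi$ of the flat
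connection of $V'^{\oplus k}$. This path is constant near $\gamma_0$.

Let $(M,\s)$ be a closed spin 4-manifold and let $c:M\to B$ be smooth
and admissible. Choose a metric on $M$. The connections $c^*A_s$ give
a path $D_s$ of real Dirac operators of index zero, from
$D_0=D_V^{\oplus k}$ to $D_1=D_{V'}^{\oplus k}$.

\begin{df}
We set $\eps(M,\s,c)=1$ if transport along $D_s$ takes
$o_V^{\oplus k}$ to $o_{V'}^{\oplus k}$, and $\eps(M,\s,c)=-1$
otherwise.
\end{df}

\begin{prop}\label{prop:inv}
The sign $\eps(M,\s,c)$ depends neither on the metric nor on the
choice of $c$ in its homotopy class. It is multiplicative under
disjoint union.
\end{prop}

\begin{proof}
A path of metrics and a homotopy of maps, together with the parameter
$s$, give a square of operators. On the sides $s=0$ and $s=1$ the
homotopy identifies the flat bundles, and transport preserves the
Seiberg-Witten orientations by Lemma \ref{lem:swor}. This proves the
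first claim. The second is the product formula for the degree.
\end{proof}

It follows that $\eps$ is preserved by any orientation-preserving
diffeomorphism which respects $\s$ and $c$.

\section{4-Manifolds with circle actions}

We now compute $\eps$ by reducing to three dimensions. Let $Y$ be a
closed 3-manifold with positive scalar curvature. Let $\iota$ be an
orientation-preserving isometry with $\iota^2=1$, possibly the
identity. Its mapping torus $M$ has a local product metric of positive
scalar curvature, and the suspension flow is a fixed point free circle
action. A spin structure $\s$ on $M$ consists of a spin structure on
$Y$ and a lift $\tilde\iota$ of $\iota$. Spinors on $M$ are then
families $\Phi(t)$ of spinors on $Y$ with
$\Phi(t+1)=\tilde\iota\,\Phi(t)$. A map $c:Y\to B$ with
$c\circ\iota=c$ defines a map $c:M\to B$, which we assume to be
admissible.

\begin{prop}\label{prop:torus}
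\mbox{}
\begin{enumerate}
\item If $\tilde\iota=-1$ or $\tilde\iota^{\,2}=-1$, then
$\eps(M,\s,c)=1$.
\item Suppose that $\iota$ is free or is the identity, and that $\s$
is pulled back from $\bar Y=Y/\iota$. Then
$\sigma=k\bigl(\xi(\bar Y,V)-\xi(\bar Y,V')\bigr)$ is an integer, and
$\eps(M,\s,c)=(-1)^\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:swor} we have to compare the canonical orientations
at the two ends of the path $D_s$. Write
$D_s=\partial_t+D^Y_s$, where $D^Y_s$ is the self-adjoint Dirac
operator on $Y$. The two summands commute, and $\partial_t$ is
skew-adjoint. Hence
\[
\|D_s\Phi\|_{L^2}^2=\|\partial_t\Phi\|_{L^2}^2+\|D^Y_s\Phi\|_{L^2}^2 .
\]
So $D_s$ is invertible on the orthogonal complement of
$\ker\partial_t$ for every $s$. The space $\ker\partial_t$ consists of
the $\tilde\iota$-invariant spinors on $Y$. In case (1) it is zero,
and the claim follows.

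In case (2) it is the space of spinors on $\bar Y$. Along a path of
real self-adjoint operators the canonical orientation flips each time
an eigenvalue crosses zero. Thus $\eps=(-1)^{\mathrm{sf}}$, where
$\mathrm{sf}$ is the spectral flow of $D^{\bar Y}_s$. By the index
theorem of \cite{APS} on $\bar Y\times[0,1]$,
\[
\pm\,\mathrm{sf}=\sigma\pm\int_{\bar Y}c^*\Theta ,
\]
where $\Theta\in\Omega^3(B)$ is the transgression of $\mathrm{ch}_2$
along the path $A_s$. The ends of this path are flat, so $\Theta$ is
closed. Since $H^3(B;\BR)=0$, it is exact. Therefore
$\mathrm{sf}=\pm\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem C(1)]
The double cover of $P$ defined by $\ell$ is a rational homology
sphere, so $H^*(P;\ell)=0$ and the projection is admissible. Apply
Proposition \ref{prop:torus} with $Y=P$ and $\iota=1$. For $\s_-$ we
have $\tilde\iota=-1$, so $\eps=1$. For $\s_+$ the integer $\sigma$ is
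odd by Lemmas \ref{lem:eta} and \ref{lem:k}, so $\eps=-1$.
\end{proof}

\section{Connected sums with homotopy spheres}

In this section we prove Theorem C(2). The method is Bauer's
permutation of necks \cite{Bau}. We give the details because we need
to follow the orientations.

\subsection{Three necks}

Let $c:\pi_1(M)\to G$ be admissible and onto, and let $\Sigma$ be a
homotopy 4-sphere. Choose a loop in $M$ representing an element of
$c^{-1}(x)$, and a tubular neighborhood $\nu\cong S^1\times D^3$ of
it. Homotope $c$ so that it projects $\nu$ onto $\gamma_0$, and form
the connected sum inside $\nu$. Then
\[
M\#\Sigma=N_1\cup_HN_2,\qquad N_1=M\setminus\mathrm{int}\,\nu,\quad
N_2=\nu\#\Sigma,\quad H=S^1\times S^2 .
\]
Write $Z=S^1\times S^3$ as the union $\nu_1\cup_H\nu_2$ of two copies
of $\nu$, and put
\begin{align*}
\mathbf M&=(N_1\cup N_2)\sqcup(\nu_1\cup\nu_2)\sqcup(\nu_1\cup\nu_2)
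=(M\#\Sigma)\sqcup Z\sqcup Z,\\
\mathbf M'&=(N_1\cup\nu_2)\sqcup(\nu_1\cup\nu_2)\sqcup(\nu_1\cup N_2)
=M\sqcup Z\sqcup(Z\#\Sigma).
\end{align*}
The second manifold is obtained from the first by a cyclic permutation
of the right-hand pieces. On $Z$ and on $Z\#\Sigma$ the map $c$ takes
values in $\gamma_0$. There the equations for $V$ and $V'$ coincide
and the path $A_s$ is constant, so $\eps=1$. It remains to prove that
$\eps(\mathbf M)=\eps(\mathbf M')$.

Give $H$ a product metric of positive scalar curvature, and insert a
neck $[-T,T]\times H$ into each of the three components. Over the
necks the three copies of each bundle are identified. We regard a
section there as a triple of sections over one neck, and measure it by
the Euclidean norm of the triple. In this section $\|\cdot\|$ is the
resulting supremum norm.

For the moment fix one of the bundles $V$, $V'$. On the neck
$\D=\varsigma(\partial_t+L)$, where $\varsigma$ is the symbol of $\D$
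at $dt$ and $L$ is self-adjoint and elliptic. The operator $L$ is
invertible, because $\scal>0$ and $H^*(H;\ell)=0$. Hence bounded
solutions of $\D u=0$ decay exponentially on a half cylinder and
vanish on $\BR\times H$. Let $N$ be any of the pieces
$N_1,N_2,\nu_1,\nu_2$, and let $N^+$ be $N$ with an infinite
cylindrical end. By the Mayer-Vietoris sequence, $H^*(N;\ell)=0$.

\begin{lem}\label{lem:lin}
There is a constant $C$ such that $\|a\|\le C\|\delta a\|$ for all
bounded smooth $\ell$-valued 1-forms on $N^+$, and on $\mathbf M$ and
$\mathbf M'$ for all large $T$.
\end{lem}

\begin{proof}
Otherwise there are forms with $\|a_i\|=1$ and $\|\delta a_i\|\to0$,
with $T\to\infty$ in the closed cases. Look near points where
$|a_i|\ge\frac12$. By interior elliptic estimates a subsequence
converges to a nonzero bounded solution of $\delta a=0$ on
$\BR\times H$ or on some $N^+$. The first case has been excluded. In
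the second case $a$ decays exponentially, so $d^+a=0$ implies $da=0$
by Stokes' theorem. Thus $a=dh$ for a section $h$ of $\ell$. Since
$H^0(H;\ell)=0$, the Poincar\'e inequality on $H$ shows that $h$
decays as well. Then $\int|a|^2=\int\langle h,d^*a\rangle=0$, a
contradiction.
\end{proof}

\begin{lem}\label{lem:nonlin}
For $0\le\beta\le1$, every bounded solution of $\D u+\beta Q(u)=0$ on
$\BR\times H$ is zero. There is a constant $R_0$ which bounds all
bounded zeros of $f$ on each $N^+$, and all zeros of $f$ on
$\mathbf M$ and $\mathbf M'$ for large $T$.
\end{lem}

\begin{proof}
For the first claim we may assume $\beta>0$, and then $\beta=1$ after
rescaling $u$. Passing to a limit of translates, we obtain a solution
for which $|\Phi|$ attains the supremum of the original spinor. By
\eqref{eq:weitz} this supremum is zero. Then $\delta a=0$, so $a=0$.

By the first claim, a bounded zero of $f$ on $N^+$ tends to zero along
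the end. So on $N^+$, as on $\mathbf M$ and $\mathbf M'$, the maximum
principle bounds $|\Phi|$ in terms of the scalar curvature. Lemma
\ref{lem:lin} then bounds $a$.
\end{proof}

\subsection{The homotopy}

Choose a cutoff function $\chi(t)=\chi_0(t/T)$ with values in $[0,1]$,
equal to $1$ for $|t|\le T/3$ and to $0$ for $|t|\ge2T/3$. Choose a
path $U(t)=U_0(t/T)$ in $SO(3)$ which is the identity for $t\le-T/3$
and the matrix of our cyclic permutation for $t\ge T/3$. It defines an
isometry $U$ from sections over $\mathbf M$ to sections over
$\mathbf M'$. If primes denote operators on $\mathbf M'$, then
\[
U^{-1}\D'U=\D+E,\qquad E=\varsigma\,U^{-1}\partial_tU=O(1/T).
\]
Wherever $\chi\ne1$, the map $U$ simply identifies the corresponding
parts of $\mathbf M$ and $\mathbf M'$. Consider the maps
\[
f_{r,r'}=\D+r'E+(1-r\chi)Q,\qquad f'_r=\D'+(1-r\chi)Q',
\qquad 0\le r,r'\le1 .
\]
We have $f_{0,0}=f$, $\ f'_0=f'$ and $f_{1,1}=U^{-1}f'_1U$.

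\begin{lem}\label{lem:sphere}
Fix $R>\sqrt3R_0$. For large $T$, none of the maps $f_{r,r'}$, $f'_r$
has a zero of norm $R$.
\end{lem}

\begin{proof}
Suppose there are such zeros $u_i$ with $T_i\to\infty$, and choose
points where $|u_i|=R$. Pass to a subsequence. If the points stay a
bounded distance from the pieces, then the $u_i$ converge near them to
bounded zeros of $f$ on the manifolds $N^+$, at most three in number,
with total norm $R$ at some point. If the points move off into the
necks, then translates of the $u_i$ converge to a nonzero triple of
bounded solutions of $\D u+\beta Q(u)=0$ on $\BR\times H$. Here
$\beta$ is constant because $\partial_t\chi=O(1/T)$. Both cases
contradict Lemma \ref{lem:nonlin}.
\end{proof}

\begin{proof}[Proof of Theorem C(2)]
Take $T$ so large that Lemma \ref{lem:sphere} holds for both $V$ and
$V'$. By Lemma \ref{lem:lin} we may also assume that $\delta+r'E$ is
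invertible for all $r'$. The ball of radius $R$ contains all zeros of
$f$ and of $f'$, and the degree on this ball is constant along our
homotopies. Consequently transport along $D_V+r'E$, followed by
conjugation by $U$, takes the Seiberg-Witten orientation on
$\mathbf M$ to the one on $\mathbf M'$. The same holds for $V'$.

Over the necks the connections $c^*A_s$ are independent of $s$ and are
the same on all three. Hence $D_s+r'E$ is a square of operators, whose
side $r'=1$ is conjugate under $U$ to the path $D'_s$ on $\mathbf M'$.
We have just seen that the sides $s=0$ and $s=1$ preserve the
Seiberg-Witten orientations. Therefore
$\eps(\mathbf M)=\eps(\mathbf M')$.
\end{proof}

\section{Results}\label{sec:results}

We can now prove Theorem B. The geometrization theorem is used freely.
In particular a closed irreducible 3-manifold is either spherical or
covered by $\BR^3$.

\begin{prop}\label{prop:flip}
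Let $Y$ be a closed irreducible spin 3-manifold whose fundamental
group is not cyclic, and let $X=S^1\times Y$. If $\Sigma$ is a
homotopy 4-sphere, then no orientation-preserving diffeomorphism
$X\#\Sigma\to X$ induces the identity on $\pi_1$ and pulls $\s_-$ back
to $\s_+$.
\end{prop}

\begin{proof}
If $Y$ is a metacyclic prism manifold, this follows at once from
Theorem C.

The other cases are classical in nature (cf.\ \cite{He}). Put
$\pi=\pi_1(Y)$. The manifold $\Sigma$ is a spin boundary, and
$(X,\s_-)$ bounds $D^2\times Y$. So the diffeomorphism would make
$(X,\s_+)$ trivial in $\Omega_4^{\mathrm{spin}}(B\pi)$. If $Y$ is
aspherical this is false, since the preimage of a point of $Y=B\pi$ is
the nonbounding circle.

Otherwise $\pi$ is finite with noncyclic Sylow 2-subgroups, and so it
contains the quaternion group $Q_8$. After passing to a cover we may
assume $\pi=Q_8$. In the Atiyah-Hirzebruch spectral sequence,
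$(X,\s_+)$ is represented by the generator of
$E^2_{3,1}=H_3(Q_8;\BZ_2)$. The only differential which can hit this
class is $d_2:H_5(Q_8;\BZ)\to H_3(Q_8;\BZ_2)$. It is reduction modulo
two followed by the dual of $Sq^2$ \cite{Te}. The group
$H^3(Q_8;\BZ_2)$ is spanned by products of classes of degree one, and
all such products of degree five vanish. Thus $Sq^2=0$ on $H^3$, and
$(X,\s_+)$ is not a boundary.
\end{proof}

Let $Y$ be a closed connected 3-manifold. Build it from a punctured
3-sphere $Y_0$ by attaching its once-punctured irreducible summands
$Y_1^\circ,\dots,Y_p^\circ$ and some copies of $S^2\times[0,1]$. Let
$\tau_i$ be the twist along a sphere parallel to $\partial Y_i^\circ$
just inside $Y_0$. Let $\theta_j$ be the twists along the
nonseparating spheres. We use the following known facts (\cite{Mc},
\cite[\S2]{HW}).

\begin{itemize}
\item An orientation-preserving diffeomorphism of $Y$ which induces an
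inner automorphism of $\pi_1(Y)$ is isotopic to a product of the
$\tau_i$ and $\theta_j$.
\item Up to isotopy these twists commute and have order at most two.
The product $\tau_1\cdots\tau_p$ is trivial, and $\tau_i$ is trivial
if $Y_i$ is a lens space.
\end{itemize}

\begin{thmB}
A diffeomorphism of a closed connected oriented 3-manifold which is
smoothly pseudo-isotopic to the identity is isotopic to the identity.
\end{thmB}

\begin{proof}
Let $\Psi:Y\times[0,1]\to Y\times[0,1]$ be a pseudo-isotopy from the
identity to $\varphi$. We may assume that $\varphi$ is a product of
twists as above, and that $\Psi$ is a product near both ends. Fix a
spin structure on $Y$. It is preserved by $\varphi$ and by each
$\tau_i$, whereas the $\theta_j$ change it by linearly independent
classes in $H^1(Y;\BZ_2)$. Therefore we can take
$\varphi=\prod\tau_i^{e_i}$. If $p\le1$ there is nothing more to
prove, so assume $p\ge2$.

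Lift $\Psi$ to the spin frame bundle, starting from the identity over
$Y\times0$. Over $Y\times1$ we get a lift of $\varphi$. It equals
$(-1)^e$ on the part of $Y_0$ inside the twisting spheres, for some
$e\in\BZ_2$. Crossing the support of a twist changes the sign, so the
lift equals $(-1)^{e+e_i}$ on $Y_i^\circ$. We claim that $e+e_i=0$
unless $Y_i$ is a lens space. The theorem follows from the claim,
because
\[
\varphi\simeq(\tau_1\cdots\tau_p)^e\prod\tau_i^{\,e+e_i}.
\]

Suppose that $e+e_i=1$ and that $Y_i$ is not a lens space. Let
$\hat Y$ be the cover of $Y$ with group $\pi_1(Y_i)$. It contains a
copy of $Y_i^\circ$. The closure of the complement of this copy is a
simply connected tree of punctured copies of $S^3$ and $\BR^3$. So it
is an increasing union of 3-balls with finitely many holes. It follows
that every compact subset of $\hat Y$ lies in a compact submanifold
$C\supset Y_i^\circ$ which embeds in $Y_i$ as the complement of
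finitely many balls, by the identity on $Y_i^\circ$. This embedding
preserves spin structures, since it does so on $Y_i^\circ$.

The map $\varphi$ fixes a base point in $Y_i^\circ$ and acts trivially
on $\pi_1(Y)$. Hence the track of the base point under $\Psi$ is
central in $\pi_1(Y)$. This group is a nontrivial free product, so the
track is null-homotopic. Thus $\Psi$ lifts to an embedding
\[
Y_i^\circ\times[0,1]\longrightarrow\hat Y\times[0,1]
\]
which is the inclusion near {\em both} ends. Its image lies in some
$C\times[0,1]$, and we regard it as an embedding into
$Y_i\times[0,1]$. Extend it by the identity over thin collars of
$Y_i\times0$ and $Y_i\times1$, and then identify the ends. With
$X=S^1\times Y_i$, the result is an embedding of $X$ minus an open
4-ball into $X$. It induces the identity on $\pi_1$. Since $e+e_i=1$,
it pulls $\s_-$ back to $\s_+$.

The complement of the image is bounded by a 3-sphere. It is simply
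connected by van Kampen's theorem, and it has Euler characteristic
one. So it is a homotopy ball. We have produced a diffeomorphism
$X\#\Sigma\to X$ of the kind excluded by Proposition \ref{prop:flip}.
This proves the claim.
\end{proof}

The proof does not use the theorem of Friedman and Witt. For their
twist $e_1\ne e_2$, so the claim fails for one of the two summands.
This shows directly that the twist is not smoothly pseudo-isotopic to
the identity.

\section{Examples}

Here we construct the manifolds of Theorem A. Let $P$ be a metacyclic
prism manifold and let $P^\circ$ be $P$ minus an open ball. Consider
the involutions
\[
\iota_0=\mathrm{diag}(1,1,-1,-1),\qquad
\iota_1=\mathrm{diag}(-1,-1,-1,-1)
\]
of $S^3$. Both exchange a small round ball centered at $(0,0,1,0)$
with the opposite ball. Replace the first ball by $P^\circ$. Replace
the second by another copy of $P^\circ$, attached by means of
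$\iota_i$. We obtain a manifold $Y_i\cong P\#P$ with an involution,
again called $\iota_i$, which exchanges the two copies. Let $X_i$ be
its mapping torus.

The suspension flow has period two. On $X_1$ it is a free circle
action with quotient $P\#\RP^3$. On $X_0$ the quotient is $P$, with an
unknotted circle of isotropy $\BZ_2$ lying in a ball. The
Gromov-Lawson construction \cite{GL}, performed in the same way at the
two balls, gives invariant metrics of positive scalar curvature on
$Y_0$ and $Y_1$. This proves parts (1) and (2) of Theorem A.

\subsection{The manifolds are homeomorphic}

Let $R_\vartheta$ be rotation through the angle $\vartheta$ in the
first two coordinates, so that $\iota_1=R_\pi\iota_0$. Let $z$ be the
third coordinate on the neck between the two balls. Choose a function
$\vartheta(z)$ which is $0$ near the first ball and $\pi$ near the
second. Applying $R_{\vartheta(z)}$ on the neck, and the identity on
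both copies of $P^\circ$, gives a diffeomorphism $\psi:Y_0\to Y_1$. On
the neck, $\psi^{-1}\iota_1\psi$ differs from $\iota_0$ by rotation
through an angle which runs from $0$ to $2\pi$. Hence $X_1$ is the
mapping torus of $\tau\iota_0$, where $\tau$ is the twist along the
separating sphere.

\begin{thm}[Kwasik-Schultz \cite{KS}]
Let $Y$ be the connected sum of two metacyclic prism manifolds, and
let $\tau$ be the twist along the separating sphere. Then some
homeomorphism of $Y\times[0,1]$ restricts to the identity on
$Y\times0$ and to $\tau$ on $Y\times1$.
\end{thm}

Pseudo-isotopic homeomorphisms have homeomorphic mapping tori. So
$X_0$ is homeomorphic to $X_1$. This is our only use of \cite{KS}.

\subsection{The manifolds are not diffeomorphic}

Let $h\in\pi_1(X_i)$ be the class of a principal orbit. It is central,
and
\[
\pi_1(X_i)/\langle h\rangle\cong G*\BZ_2 .
\]
This quotient has trivial center, so $\langle h\rangle$ is the center
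of $\pi_1(X_i)$. For $X_0$ the factor $\BZ_2$ is generated by an
exceptional orbit.

Let $c_1$ be the composite $X_1\to P\#\RP^3\to P\subset B$, in which
the second map collapses the summand $\RP^3$. The double cover of
$P\#\RP^3$ defined by $\ell$ is a rational homology sphere. By the
Gysin sequence, $c_1$ is admissible. Let $\s_1$ be a spin structure on
$X_1$ pulled back from $P\#\RP^3$.

The Gromov-Lawson metric on $P\#\RP^3$ can be chosen so that the trace
of the connected sum has positive scalar curvature and is a product
near its boundary \cite{Ga}. The flat bundles $V$ and $V'$ extend over
the trace, and both are trivial on $\RP^3$. The twisted Dirac
operators on the trace have index zero by the Lichnerowicz formula,
and their index densities are equal. As in \cite{BG}, the index
theorem gives
\[
\xi(P\#\RP^3,V)-\xi(P\#\RP^3,V')=\xi(P,V)-\xi(P,V').
\]
By Lemma \ref{lem:eta} and Proposition \ref{prop:torus}(2),
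\begin{equation}\label{eq:X1}
\eps(X_1,\s_1,c_1)=-1 .
\end{equation}

Suppose that $F:X_0\to X_1$ is a diffeomorphism, and orient $X_0$ so
that $F$ preserves orientation. Put $\s_0=F^*\s_1$ and $c_0=c_1F$. The
map $F$ preserves centers, so it induces an automorphism of
$G*\BZ_2$. The maximal finite subgroups of this group are the
conjugates of the two factors, and $|G|>2$. So the automorphism takes
the factor $\BZ_2$ to a conjugate of itself. Consequently $c_0$ kills
$h$ and the exceptional orbit, and it factors through $G$. Up to
homotopy it is therefore induced by an $\iota_0$-invariant map
\[
Y_0\longrightarrow P\longrightarrow B ,
\]
where the first arrow collapses the neck and identifies the two copies
of $P^\circ$.

The involution $\iota_0$ rotates through the angle $\pi$ about a fixed
circle. Hence every lift of it to a spin structure has square $-1$.
Proposition \ref{prop:torus}(1) applies with either orientation, and
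gives $\eps(X_0,\s_0,c_0)=1$. This contradicts \eqref{eq:X1} and
Proposition \ref{prop:inv}. So $X_0$ and $X_1$ are not diffeomorphic.

\subsection{One blow-up is enough}

The two copies of $P^\circ$ sweep out $S^1\times P^\circ\subset X_0$.
Move the support of $\tau$ into a collar of the first copy. This shows
that $X_1$ is obtained from $X_0$ by removing $S^1\times P^\circ$ and
gluing it back with the map $(t,v)\mapsto(t,R_tv)$ of $S^1\times S^2$.
Now $S^1\times P^\circ$ is the exterior of the loop
$S^1\times\mathrm{pt}$ in $S^1\times P$, and the two gluings
correspond to the two framings of this loop.

After a connected sum with $\CP^2$ or $\overline{\CP}^2$, an arc of
the loop can be swept across a sphere of square $\pm1$. This isotopy
returns the loop to itself and changes its framing. By isotopy
extension the gluing map extends to a diffeomorphism of the blown-up
exterior. This proves part (3) and completes the proof of Theorem A.
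\hfill$\Box$

\section{Final remarks}

The manifolds $X_0$ and $X_1$ are both double covered by
$S^1\times(P\#P)$. For each of them, every twisted Seiberg-Witten
degree of the kind used here has absolute value one. Only the relative
signs see the difference.

Exceptional orbits play a role in the construction. On the total space
of a circle bundle there is always a spin structure pulled back from
the base, while the exceptional orbits of $X_0$ force spinors to be
antiperiodic along the principal orbits. We do not know an exotic pair
in which both circle actions are free.

Torsion plays a role as well, since the comparison of signs needs two
flat bundles whose difference has odd order. This suggests that the
expected rigidity may survive without it.

\begin{conj}
Two closed oriented 4-manifolds with nontrivial smooth circle actions
and torsion-free fundamental groups are diffeomorphic if they are
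homeomorphic.
\end{conj}

\end{document}
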